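\documentclass[12pt,a4paper]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\KK}{\mathcal{K}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ram}{ram}

\begin{document}

\title[Polynomials with mixed reduction]{Lehmer-type lower bounds for canonical heights of polynomials with mixed reduction}
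\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a polynomial over a number field. Suppose that at one finite place, of residue characteristic larger than $\deg f$, it has both a repelling and a non-repelling cycle. We prove that every point $\alpha$ of degree $D$ with infinite orbit satisfies
$$\hh_f(\alpha)\ \ge\ c_1D^{-c_2},$$
and that the orbit of a preperiodic point of degree $D$ has $O(\log 2D)$ elements. Thus the degree of every periodic point is exponential in its period. Earlier bounds of polynomial decay towards the dynamical Lehmer conjecture required the map to lift Frobenius or to come from an algebraic group. We use instead the action of inertia on the non-archimedean Julia set. The degree of $f$ need not be a prime power, and recurrent critical points are allowed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f$ be a polynomial of degree $d\ge2$ over a number field $K$, with iterates $f^{(n)}$ and canonical height $\hh_f$. For $\alpha\in\Kbar$ put $D=[K(\alpha):K]$ and $\alpha_n=f^{(n)}(\alpha)$. Silverman's dynamical Lehmer conjecture \cite[Conj.~3.25]{Sil} predicts that $\hh_f(\alpha)\gg1/D$ whenever the orbit of $\alpha$ is infinite. For a general $f$ it is open even with an arbitrary power of $D$ in the denominator. Baker \cite{Bak} showed that a field of degree $D$ contains $O(D\log D)$ points of height below a small multiple of $1/D$. Applied to an orbit, this gives only $\hh_f(\alpha)\ge\exp(-O(D\log D))$.

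Bounds of polynomial decay have come from two sources. One is a group law, as in Dobrowolski's theorem for $x^d$ \cite{Dob}. The other is a congruence between $f$ and a Frobenius map. Habegger and Schmidt \cite{HS21,HS26} obtained the bound $c/D^2$ for a class of postcritically finite polynomials, and Mello \cite{Mel} obtained $D^{-1-o(1)}$ for all monic integral $f$ with $d=p^r$ and $f\equiv x^d+c\pmod p$. Most polynomials have neither structure.

The situation is similar for finite orbits. Baker's theorem bounds their length by $O(D\log D)$. For postcritically finite polynomials as in \cite{HS26}, the preperiod is $O(\log D)$ and the period is $O(D)$. The field generated by \emph{all} points of period $n$ has degree exponential in $n$ \cite{Yap,DY}, but this does not bound the degree of a given point.

We treat both problems under a hypothesis of a different kind. Let $v$ be a finite place of $K$, of residue characteristic $p$, and let $\CC_v$ be the completion of an algebraic closure of $K_v$. A cycle of $f$ in $\CC_v$ is \emph{repelling} if its multiplier has absolute value $>1$; the point at infinity is not counted as a cycle. We say that $f$ has \emph{potentially good reduction} at $v$ if it is affinely conjugate over $\CC_v$ to a monic polynomial with integral coefficients. In that case no cycle is repelling.

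\begin{definition}\label{def:mixed}
The polynomial $f$ has \emph{mixed reduction} at $v$ if it does not have potentially good reduction at $v$ and has a non-repelling cycle in $\CC_v$. It is \emph{tame} at $v$ if its degree on every disc of $\CC_v$ is prime to $p$, which is automatic when $p>d$.
\end{definition}

So the reduction is mixed as soon as one multiplier of $f$ is integral in $\CC_v$ and another is not.

\begin{mainthm}\label{thm:A}
Let $f\in K[x]$ be tame with mixed reduction at some finite place. There are $c_1,c_2>0$, depending only on $f$ and $K$, such that every $\alpha\in\Kbar$ with infinite orbit satisfies
$$\hh_f(\alpha)\ \ge\ c_1\,[K(\alpha):K]^{-c_2}.$$
\end{mainthm}

\begin{mainthm}\label{thm:B}
For $f$ as in Theorem \ref{thm:A} there is $c_3>0$ such that the orbit of every preperiodic $\alpha\in\Kbar$ has at most $c_3\log\bigl(2[K(\alpha):K]\bigr)$ elements.
\end{mainthm}

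The theorems apply, for instance, to every polynomial with a periodic critical point or a parabolic cycle, unless it has potentially good reduction at all places with $p>d$. They also apply whenever $f$ has integral coefficients at such a place and its reduction has degree between $2$ and $d-1$ (\S\ref{sec:examples}).

The logarithm in Theorem \ref{thm:B} is optimal, because a point of period $n$ has degree at most $d^n$. The statement is false for $x^2$, as the roots of unity of order $3^k$ show. Theorem \ref{thm:A} falls short of the conjecture: our exponent $c_2$ depends on $f$ and is larger than $1$. Also, $x^d+c$ is never tame with mixed reduction, so our results do not contain those of \cite{Mel}.

The proof has three parts.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item Mixed reduction provides an annulus in $\CC_v$ on which an iterate of $f$ behaves like $z^s$, with $s\ge2$. A point whose orbit makes a long visit to this annulus is highly ramified, so it is moved by a small subgroup of inertia. The same subgroup preserves the disc of points that shadow a given orbit, provided that orbit avoids a certain exceptional set. We choose the annulus so that entering the exceptional set is at most a constant times as likely as a long visit, whatever the critical orbits do (\S\ref{sec:ram}).
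\item Consequently, a conjugate of $\alpha$ whose first long visit comes late is usually very close to another conjugate. If $\hh_f(\alpha)$ is tiny, the discriminant allows this for few conjugates. So the visits at different times must be correlated, and this puts many pairs $(\alpha_a,\alpha_b)$ on plane curves of small degree (\S\S\ref{sec:distribution} and \ref{sec:proof}).
\item These curves are images of one another under iterates of $(f,f)$. We classify such curves and conclude that $\alpha$ has a short finite orbit (\S\ref{sec:curves}).
\end{enumerate}
The idea of playing ramified clusters against a discriminant is taken from \cite[\S8]{Mel}, where the clusters are produced by Frobenius. The discs of \S\ref{sec:local} are those studied by Kiwi \cite{Kiwi} and Trucco \cite{Tru}, who related their degrees to fields of definition.

Section \ref{sec:prelim} reduces both theorems to one statement. Sections \ref{sec:local} and \ref{sec:ram} are local, Section \ref{sec:distribution} concerns the distribution of conjugates, and Section \ref{sec:curves} is geometric. The proof is completed in Section \ref{sec:proof}.

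\section{Setting and preliminaries}\label{sec:prelim}

In this section we normalise $f$, restate the theorems in terms of the time for which an orbit stays bounded, and estimate a discriminant.

From now on $f$ is tame with mixed reduction at $v$, we fix $\Kbar\subset\CC_v$, and $|\cdot|=|\cdot|_v$. Implied constants depend only on $f$, $K$ and $v$. It suffices to prove the theorems over a finite extension of $K$ and for an affine conjugate of $f$. So we assume that
$$f(x)=x^d+a_{d-2}x^{d-2}+\dots+a_0$$
and that the critical points of $f$ lie in $K$. We shall enlarge $K$ once more in \S\ref{sec:ram}. Conjugates are always taken over $K$.

For a place $w$ let $\lambda_w(x)=\lim_nd^{-n}\log\max\{1,|f^{(n)}(x)|_w\}$. If $w$ is finite, put $R_w=\max_i\{1,|a_i|_w^{1/(d-i)}\}$, so that $|f(x)|_w=|x|_w^d$ when $|x|_w>R_w$. If $w$ is infinite, choose $R_w\ge1$ so large that $|x|_w>R_w$ implies $|f(x)|_w>|x|_w$ and $\lambda_w(x)\ge1$. Almost all $R_w$ equal $1$. We write $R=R_v$; then $R>1$, because the reduction at $v$ is not good.

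Call $\alpha$ \emph{$n$-bounded} if $|f^{(n)}(x)|_w\le R_w$ for every place $w$ of $K$ and every conjugate $x\in\CC_w$ of $\alpha$. Then, for $k\le n$, the point $\alpha$ is $k$-bounded and $\alpha_k$ is $(n-k)$-bounded. Our goal is the following statement.

\begin{theorem}\label{thm:time}
If $\alpha$ has degree $D$, is $n$-bounded, and $\alpha_0,\dots,\alpha_n$ are distinct, then $n\ll\log2D$.
\end{theorem}

\begin{proof}[Deduction of Theorems \ref{thm:A} and \ref{thm:B}]
A preperiodic point is $n$-bounded for all $n$, which gives Theorem \ref{thm:B}. If $\alpha$ has infinite orbit, there are $n\ll\log2D$ and a place $u\mid w$ of $K(\alpha)$ with $|\alpha_n|_u>R_w$. If $u$ is infinite then $\lambda_u(\alpha_n)\ge1$. If $u$ is finite then $\lambda_u(\alpha_n)=\log|\alpha_n|_u>0$. In both cases $[K(\alpha)_u:\QQ_u]\,\lambda_u(\alpha_n)\ge\log2$. All local heights are non-negative, so $d^n\hh_f(\alpha)=\hh_f(\alpha_n)\ge\log2/([K:\QQ]D)$.
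\end{proof}

As in \cite{Bak,HS26,Mel}, we use the monic polynomials
$$P_k=\prod_j\bigl(f^{(j)}\bigr)^{\varepsilon_j},\qquad k=\sum_j\varepsilon_jd^j,\quad0\le\varepsilon_j<d.$$
The degree of $P_k$ is $k$, and
\begin{equation}\label{eq:basis}
|P_k(x)|_w\le R_w^{dJ}\qquad\text{if }k<d^J\text{ and }|f^{(J)}(x)|_w\le R_w.
\end{equation}

The conjugates of a point that stays bounded cannot be too close to each other.

\begin{lemma}\label{lem:disc}
Let $\beta$ have degree $D\ge2$ and be $J$-bounded, where $J=\lceil\log_dD\rceil$. Let $S\subset\CC_v$ be the set of its conjugates.
\begin{enumerate}[label=\rm(\alph*)]
\item One has $\sum_{x\ne y\in S}\log|x-y|\ge-O(D\log D)$.
\item Let $t>0$. If a proportion $\sigma$ of the points of $S$ are within distance $e^{-t}$ of another point of $S$, then $\sigma t\ll\log D$.
\end{enumerate}
\end{lemma}

\begin{proof}
The discriminant of the minimal polynomial of $\beta$ is the square of $\det(P_k(x))$, where $0\le k<D$ and $x$ runs over the conjugates. By \eqref{eq:basis} its absolute value at $w$ is at most $R_w^{2dJD}$, times $D^{2D}$ if $w$ is infinite. The product formula gives (a).

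On $|x|\le R$ the map $f$ is $R^{d-1}$-Lipschitz. Hence $|P_k(x)-P_k(y)|\le R^{2dJ}|x-y|$ for $x,y\in S$ and $k<D$. Partition $S$ by the equivalence relation $|x-y|\le e^{-t}$, choose one point in each class, and subtract its row from the other rows of the class. At least $\sigma D/2$ rows now have entries bounded by $R^{2dJ}e^{-t}$. So the sum in (a) is at most $O(D\log D)-\sigma Dt$, and (b) follows.
\end{proof}

\section{Local dynamics at \texorpdfstring{$v$}{v}}\label{sec:local}

In this section we describe the discs on which the first $n$ iterates of $f$ stay bounded.

We recall some standard facts \cite[Ch.~3]{Ben}. Write $r(B)$ for the radius of a disc $B\subset\CC_v$. A non-constant polynomial $g=\sum g_i(x-a)^i$ maps a disc of radius $r$ about $a$ onto a disc of the same kind, open or closed, of radius $\max_{i\ge1}|g_i|r^i$. The degree $\deg(g|B)$ is the largest index attaining the maximum if $B$ is closed, and the smallest if $B$ is open. The preimage of a disc is a finite disjoint union of discs, its \emph{components}. They are the discs mapped onto it, and their degrees add up to $\deg g$. Since $f$ is tame, comparing the expansions of $f$ and $f'$ gives
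\begin{equation}\label{eq:RH}
\deg(f|B)=1+\#\{\text{critical points in $B$, with multiplicity}\}.
\end{equation}
A disc is \emph{critical} if it contains a critical point. A \emph{postcritical} point is one of the form $f^{(k)}(\zeta)$ with $f'(\zeta)=0$ and $k\ge1$. All these points lie in $K$.

\begin{lemma}\label{lem:one}
Let $E\subset E'$ be discs such that $E'\setminus E$ contains no postcritical point. Then each component of $f^{-n}(E')$ contains exactly one component of $f^{-n}(E)$.
\end{lemma}

\begin{proof}
Let $B'$ be a component of $f^{-1}(E')$, of degree $k$, containing $t$ components of $f^{-1}(E)$. Their degrees add up to $k$, and they contain all critical points of $B'$. By \eqref{eq:RH}, $k-1=k-t$, so there is just one, say $B$. As $f(B'\setminus B)\subset E'\setminus E$, the pair $B\subset B'$ satisfies the hypothesis again, and we conclude by induction.
\end{proof}

Let $B_0=\{|x|\le R\}$. It is the preimage of $\{|x|\le R^d\}$, so $f^{-1}(B_0)\subset B_0$. The components of $f^{-n}(B_0)$ are the discs of \emph{level} $n$, and $B_n(x)$ denotes the one containing $x$. For $B$ of level $n$ put
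$$\delta(B)=\deg(f^{(n)}|B)=\prod_{k<n}\deg\bigl(f|f^{(k)}(B)\bigr),\qquad\mu(B)=\delta(B)\,d^{-n}.$$
For every $n'\ge n$, the \emph{mass} $\mu(B)$ is the proportion of the roots of $f^{(n')}$, counted with multiplicity, that lie in $B$. Counting roots also shows that if $V$ has level $m$ and $g\ge m$, then
\begin{equation}\label{eq:mixing}
V\cap f^{-g}(V)\text{ is a union of at most $d^g$ discs of level $g+m$, of total mass }\mu(V)^2.
\end{equation}

Each of these discs is surrounded by a collar whose width is determined by $\delta$.

\begin{lemma}\label{lem:levels}
\begin{enumerate}[label=\rm(\alph*)]
\item A disc $B$ of level $n$ has $\mu(B)\le(1-1/d)^n$ and $r(B)\ge R^{-dn}$.
\item Some critical point has unbounded orbit.
\item There is $\theta>0$ with the following property. If $B$ has level $n\ge1$, the closed disc $B^*\supset B$ of radius $r(B)e^{\theta/\delta(B)}$ lies in a disc of level $n-1$ and meets no disc of level $n$ other than $B$. In particular,
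\begin{equation}\label{eq:radius}
r(B_n(x))\ \le\ R\,\exp\Bigl(-\theta\sum_{k=1}^n\frac1{\delta(B_k(x))}\Bigr).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that there is only one disc of level $1$. It has degree $d$, hence radius $R^{1/d}$. It contains the roots of $f$, and so their mean $0$, since $p\nmid d$. But some root has absolute value $R>R^{1/d}$. So there are at least two discs of level $1$. Each has degree at most $d-1$, which gives the bound for $\mu$. By \eqref{eq:RH} they contain at most $d-2$ critical points, which gives (b). The bound for $r(B)$ holds because $f$ is $R^{d-1}$-Lipschitz on $B_0$.

An orbit has at most one point with $R<|x|\le R^d$. So there is $R'\in(R,R^d]$ in $|\CC_v^\times|$ such that no postcritical point satisfies $R<|x|\le R'$. Put $\theta=\log(R'/R)$, and let $B^*$ be the component of $f^{-n}(\{|x|\le R'\})$ containing $B$. It lies in a disc of level $n-1$. By Lemma \ref{lem:one} it meets no other disc of level $n$, so $f^{(n)}$ has degree $\delta(B)$ on both $B$ and $B^*$. Hence $(r(B^*)/r(B))^{\delta(B)}=R'/R$.
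\end{proof}

If $x$ has bounded orbit, its \emph{end} is $[x]=\bigcap_nB_n(x)$, and $\deg[x]$ is the eventual value of $\deg(f|B_n(x))$. By \eqref{eq:RH}, $\deg[x]>1$ exactly when $[x]$ contains a critical point. The map $f$ acts on ends by $[x]\mapsto[f(x)]$. The \emph{degree} of a cycle of ends is the product of the degrees of its members. The next lemma is the only use of the non-repelling cycle.

\begin{lemma}\label{lem:cycle}
There is a cycle of ends of degree $>1$, and there are only finitely many.
\end{lemma}

\begin{proof}
Let $x$ be a non-repelling point of period $q$. If its cycle of ends had degree $1$, then for large $n$ the map $f^{(q)}$ would send $B_{n+q}(x)$ bijectively onto the strictly larger disc $B_n(x)$, and $x$ would be repelling. Finiteness holds because each such cycle contains a critical point.
\end{proof}

\section{Ramification along an orbit}\label{sec:ram}

In this section we find two sets of comparable mass. A visit to the first forces ramification, while avoiding the second keeps the disc $B_n(x)$ stable under a subgroup of inertia.

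\subsection{The dominant cycle}
Fix a prime $\ell$ dividing the degree of some cycle of ends. Then $\ell\ne p$, by tameness. A cycle of ends of exact period $q$ and degree $s$ has $s\le(d-1)^q$. We fix a cycle for which
$$\kappa=\frac{\ord_\ell s}{\log(d^q/s)}$$
is as large as possible, and from now on $q$, $s$ and $\kappa>0$ refer to it. Put $\rho=s/d^q<1$.

Up to a constant, no disc has a better ratio than this cycle. This is a simple case of a principle familiar from ergodic optimisation.

\begin{lemma}\label{lem:optimal}
For all discs $B$ of any level, $\ord_\ell\delta(B)\le\kappa\log(1/\mu(B))+O(1)$.
\end{lemma}

\begin{proof}
Put $\psi(k)=\ord_\ell k-\kappa\log(d/k)$. For $B$ of level $n$ we must bound from above
$$\Psi(B)=\sum_{k<n}\psi\bigl(\deg(f|f^{(k)}(B))\bigr).$$
If $B$ is not critical then $\Psi(B)\le\Psi(f(B))$, as $\psi(1)<0$. Apart from finitely many, the critical discs are of the form $B_n(\zeta)$, with $\zeta$ a critical point of bounded orbit.

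Suppose that the end $[\zeta]$ is preperiodic. Then $\deg(f|B_m(f^{(k)}(\zeta)))=\deg[f^{(k)}(\zeta)]$ for all $k$, once $m$ exceeds a bound independent of $k$. The sum of $\psi$ over any cycle of ends is $\le0$, by the choice of $\kappa$. So $\Psi(B_n(\zeta))$ is bounded above.

Otherwise the ends $[f^{(k)}(\zeta)]$ are distinct, and at most $d-1$ of them have degree $>1$. So $\sum_{k<T}\psi(\deg[f^{(k)}(\zeta)])\le0$ for some $T\ge1$. Then $\Psi(B_n(\zeta))\le\Psi(f^{(T)}(B_n(\zeta)))$ for all large $n$.

Thus, outside a family of discs on which $\Psi$ is bounded above, $\Psi(B)$ is at most the value of $\Psi$ at a disc of lower level. Induction on the level finishes the proof.
\end{proof}

\subsection{Stable discs}
Choose $m_0\ge1$ such that the critical points in any one disc of level $\ge m_0$ have bounded orbits and belong to a single end. Enlarge $K$ so that it contains the roots of $f^{(m_0)}$. This does not change the discs, and now every disc of level $\le m_0$ contains a point of $K$.

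Let $\varpi$ be a uniformiser of $K_v$, and $\val$ the valuation of $\CC_v$ with $\val(\varpi)=1$. For $j\ge0$, let $F_j$ be the field obtained from the maximal unramified extension of $K_v$ by adjoining all $\varpi^{1/e}$ with $p\nmid e$ and $\ord_\ell e\le j$. Its value group is the union of the corresponding groups $\frac1e\ZZ$, and it has the same residue field as $\CC_v$. The group $G_j=\mathrm{Gal}(\overline{K_v}/F_j)$ acts on $\CC_v$ by isometries commuting with $f$. It preserves every disc that meets $F_j$.

\begin{lemma}\label{lem:stable}
Let $x\in f^{-n}(B_0)$. Suppose that no $f^{(k)}(x)$ with $k<n$ lies in a critical disc $B$, of any level, with $\ord_\ell\delta(B)>j-m_0d$. Then $G_j$ preserves $B_n(x)$.
\end{lemma}

\begin{proof}
We use induction on $n$. If $B_n(x)$ is critical, as $B_0$ is, it meets $K$ and we are done. Otherwise it suffices to find a non-critical disc $W\supset B_n(x)$ preserved by $G_j$. Indeed, $f$ is injective on $W$, and $G_j$ preserves $f(B_n(x))$ by induction.

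Let $m\le n$ be least such that $B_m(x)$ is not critical. If $m\le m_0$, take $W=B_m(x)$. Otherwise let $\zeta\in B_{m-1}(x)$ be a critical point. All critical points of $B_{m-1}(x)$ lie in $B_m(\zeta)$. Put $r=|x-\zeta|$. Let $W$ and $W'$ be the open discs of radius $r$ about $x$ and $\zeta$, and let $\Delta\subset B_{m-1}(x)$ be the closed disc of radius $r$ containing both. Then $B_m(x)\subset W$ and $B_m(\zeta)\subset W'$, so $W$ is not critical. We show that it meets $F_j$.

The images of $W$ and $W'$ under $f^{(m)}$ contain $0$. So for some $r_1$ both equal $\{|z|<r_1\}$, while the image of $\Delta$ is $\{|z|\le r_1\}$. By Lemma \ref{lem:one} some postcritical point has absolute value $r_1$, and therefore $r_1\in|K^\times|$. Expanding $f^{(m)}$ at $\zeta\in K$ gives $r^e\in|K^\times|$, where
$$e=\deg(f^{(m)}|\Delta)=\prod_{k<m}\deg\bigl(f|f^{(k)}(\Delta)\bigr)$$
is prime to $p$.

Let $k<m-m_0$. The disc $f^{(k)}(\Delta)$ contains a disc of level $m-k$, so it contains every disc of that level which it meets. Hence it contains either none or all of the critical points of $f^{(k)}(B_{m-1}(x))$. So the $k$-th factor of $e$ is either $1$ or the $k$-th factor of $\delta(B_{m-1}(x))$. The remaining $m_0$ factors are at most $d$. Thus
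$$\ord_\ell e\ \le\ \ord_\ell\delta(B_{m-1}(x))+m_0d\ \le\ j,$$
and $r\in|F_j^\times|$. As $F_j$ and $\CC_v$ have the same residue field, some $z\in F_j$ satisfies $|x-\zeta-z|<r$. Then $\zeta+z\in W\cap F_j$.
\end{proof}

\subsection{Long visits}
Let $\zeta_0$ be a critical point whose end lies in the dominant cycle. Choose $m_1$ so large that the discs of level $m_1$ around the $q$ ends of this cycle are distinct and have the same degrees as these ends. Put
$$V_i=B_{m_1+iq}(\zeta_0),\qquad A_i=V_i\setminus V_{i+1}\qquad(i\ge0).$$
Then $f^{(q)}$ maps $V_{i+1}$ onto $V_i$ with degree $s$, and $\mu(V_i)=\rho^i\mu(V_0)$.

\begin{lemma}\label{lem:visit}
\begin{enumerate}[label=\rm(\alph*)]
\item If $x\in A_i$ and $1\le g\le iq$, then $f^{(g)}(x)\notin V_i$.
\item There is an integer $j_0$ such that, for large $i$ and $j=i\ord_\ell s-j_0$, no point of $A_i\cap f^{-(m_1+iq+q)}(B_0)$ lies in $F_j$.
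\end{enumerate}
\end{lemma}

\begin{proof}
Write $f^{(q)}(x)-\zeta_0=\sum_kb_k(x-\zeta_0)^k$ and let $i\ge1$. At both radii $r(V_i)$ and $r(V_{i+1})$, the last term of maximal size is the one with $k=s$. So this term strictly dominates on $A_i$, and
$$|f^{(q)}(x)-\zeta_0|=|b_s|\,|x-\zeta_0|^s,\qquad f^{(q)}(x)\in A_{i-1}\qquad(x\in A_i).$$
This proves (a) when $q\mid g$. If $q\nmid g$, then $f^{(g)}(x)$ lies in the disc of level $m_1$ around another end of the cycle, which is disjoint from $V_0$.

Put $t(x)=\val(x-\zeta_0)+\val(b_s)/(s-1)$. For $x\in A_i$ we have $t(f^{(q)}(x))=s\,t(x)$. Moreover $t(x)\ne0$, since $f^{(q)}(x)$ is further from $\zeta_0$ than $x$ is. If $x$ is as in (b), then $f^{(iq)}(x)$ lies in a disc of level $m_1+q$ other than $V_1$. The function $t$ is constant on each of these finitely many discs. So $s^it(x)$ belongs to a fixed finite set of non-zero rationals. For large $i$ it follows that $\ord_\ell\val(x-\zeta_0)=-i\ord_\ell s+O(1)$, which gives (b).
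\end{proof}

Together, these three lemmas produce pairs of close conjugates.

\begin{proposition}\label{prop:local}
For each large $i$ there is a set $U_i$, a union of at most $d-1$ discs of various levels, each of mass $\ll\mu(V_i)$, with the following property. Let $x\in\Kbar\cap f^{-n}(B_0)$. Suppose that
\begin{enumerate}[label=\rm(\roman*)]
\item $f^{(k)}(x)\notin U_i$ for $0\le k<n$, and
\item some iterate of $x$ lies in $A_i\cap f^{-(m_1+iq+q)}(B_0)$.
\end{enumerate}
Then $B_n(x)$ contains a conjugate of $x$ other than $x$.
\end{proposition}

\begin{proof}
Let $j=i\ord_\ell s-j_0$, and let $U_i$ be the union of the critical discs $B$, of any level, with $\ord_\ell\delta(B)>j-m_0d$. At most $d-1$ of them are maximal. By Lemma \ref{lem:optimal} each has mass $\ll e^{-j/\kappa}\ll\rho^i$. By (ii) and Lemma \ref{lem:visit}, $x\notin F_j$, so some element of $G_j$ moves $x$. By (i) and Lemma \ref{lem:stable}, that element preserves $B_n(x)$.
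\end{proof}

\section{The distribution of the conjugates}\label{sec:distribution}

In this section we count the conjugates of a point in a disc, and those of a pair of points in a product of discs.

The first estimate is a form of the quantitative equidistribution theorem of Favre and Rivera-Letelier \cite{FRL}. In our setting its proof is short.

\begin{lemma}\label{lem:equi}
There is $\gamma>0$ with the following property. Let $\beta$ be as in Lemma \ref{lem:disc}, and let $\nu$ be the uniform probability measure on its conjugates in $\CC_v$. Then $|\nu(B)-\mu(B)|\ll D^{-\gamma}$ for all discs $B$ of any level.
\end{lemma}

\begin{proof}
For $x,y\in f^{-J}(B_0)$, let $r(x,y)=\max\{|x-y|,r(B_J(x))\}$. This is the radius of the smallest closed disc containing $B_J(x)$ and $B_J(y)$, so it is symmetric. For finitely supported signed measures on $f^{-J}(B_0)$ put
$$I(\eta,\eta')=-\iint\log r(x,y)\,d\eta(x)\,d\eta'(y).$$
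Write $\log(R/r(x,y))=\int_{r(x,y)}^Rdr/r$. If $\eta$ has total mass $0$, this gives
\begin{equation}\label{eq:energy}
I(\eta,\eta)=\int_0^R\sum_\Delta\eta(\Delta)^2\,\frac{dr}r,
\end{equation}
where $\Delta$ runs over the closed discs of radius $r$ that contain a disc of level $J$.

Let $\nu_0$ be the uniform measure on the roots $y$ of $f^{(J)}$, with multiplicity. For every $x$, the product $\prod_yr(x,y)$ is the supremum of $|f^{(J)}|$ on $B_J(x)$, which is $R$. Hence $I(\nu,\nu_0)=I(\nu_0,\nu_0)=-d^{-J}\log R$. Lemma \ref{lem:disc}(a), with Lemma \ref{lem:levels}(a) for the diagonal terms, gives $I(\nu,\nu)\le O(D^{-1}\log D)$. So $\eta=\nu-\nu_0$ satisfies $I(\eta,\eta)\ll D^{-1}\log D$.

Let $B$ have level $m$, with $1\le m\le J/2$. Every disc $\Delta$ between $B$ and $B^*$ has $\eta(\Delta)=\nu(B)-\mu(B)$. So \eqref{eq:energy} gives
$$|\nu(B)-\mu(B)|^2\ \ll\ d^mD^{-1}\log D\ \ll\ D^{-1/2}\log D.$$
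A disc of higher level lies in one of level $\lfloor J/2\rfloor$, whose mass is at most $(1-1/d)^{\lfloor J/2\rfloor}$. For such a disc both $\mu$ and $\nu$ are therefore $O(D^{-\gamma})$, with a suitable $\gamma>0$.
\end{proof}

For pairs we need only an upper bound of the right order, and an auxiliary polynomial provides it.

\begin{lemma}\label{lem:pairs}
Let $V$ be a disc of level $m\ge1$ containing $\zeta_0$, and put $N=d^{4m}$. Let $\beta,\beta'\in\Kbar$ be $4m$-bounded. Suppose that no non-zero polynomial in $K[x,y]$ of degree $<N$ in each variable vanishes at $(\beta,\beta')$. Then the proportion $\sigma$ of the conjugates of $(\beta,\beta')$ that lie in $V\times V$ satisfies $\sigma\ll\mu(V)^2$.
\end{lemma}

\begin{proof}
Put $T=d^{3m}$. On $V^*$ we have $|f^{(j)}|\le R$ for $j<m$, and $|f^{(j)}|\le R^{d^{j-m+1}}$ for $j\ge m$. Hence $|P_k|\le e^{O(T)}$ on $V^*$ for $k<N$. Consider
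$$Q(x,y)=\sum_{k,l<N}n_{kl}P_k(x)P_l(y)=\sum_{a,b}Q_{ab}(x-\zeta_0)^a(y-\zeta_0)^b,\qquad n_{kl}\in\ZZ.$$
Then $|Q|\le e^{cT}$ on $V^*\times V^*$, for a constant $c$. So the coefficients $Q_{ab}\in K_v$ satisfy
$$|Q_{ab}|\,r(V)^{a+b}\ \le\ \exp\bigl(cT-(a+b)\theta/\delta(V)\bigr).$$
We want the left side to be at most $e^{-T}$ for all $a,b$. Since $T\delta(V)=N\mu(V)$, this is automatic except for $O(N^2\mu(V)^2)$ pairs $(a,b)$. For each of those it asks that $Q_{ab}$, which ranges over a ball of $K_v$, lie in a subgroup of index $e^{O(T)}$. There are $N^2$ unknowns. The box principle gives a solution $Q\ne0$ with $|n_{kl}|_\infty\le H$ and $\log H\ll1+T\mu(V)^2$. It satisfies $|Q|\le e^{-T}$ on $V\times V$.

By hypothesis $Q(\beta,\beta')\ne0$. By \eqref{eq:basis} its conjugates at a place $w$ are bounded by $R_w^{8dm}$, times $N^2H$ if $w$ is infinite. The product formula gives $\sigma T\ll\log H+m$. Thus $\sigma\ll\mu(V)^2+md^{-3m}$, and we conclude because $\mu(V)\ge d^{-m}$.
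\end{proof}

\section{Curves whose images have small degree}\label{sec:curves}

In this section we classify the curves whose degree does not grow under high iterates of $(f,f)$. We work over $\CC$, through a fixed embedding of $\Kbar$.

Let $\KK\subset\CC$ be the filled Julia set of $f$. We use the following theorem of Dinh \cite{Dinh}, in the form given by Pakovich \cite{Pak08}; see also \cite[Thm.~3.2]{Pak17}.

\begin{theorem}\label{thm:dinh}
Let $E\subset\CC$ be an infinite compact set which is neither a segment nor a union of concentric circles. Let $X,Y$ be non-constant polynomials with $\deg X\le\deg Y$ and $X^{-1}(E)=Y^{-1}(E)$. Then $Y=H\circ X$ for a polynomial $H$ with $H^{-1}(E)=E$.
\end{theorem}

A filled Julia set has one of the excluded shapes only for conjugates of $x^d$ and of $\pm T_d$, where $T_d$ is the Chebyshev polynomial \cite[\S4.2]{Pak17}. These are postcritically finite, and by Lemma \ref{lem:levels}(b) our $f$ is not. So the theorem applies to $\KK$.

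By a \emph{curve} we mean an irreducible curve $C\subset\PP^1\times\PP^1$ on which neither coordinate is constant. We regard $x$ and $y$ as functions on its normalisation $\widetilde C$, and call the larger of their degrees the \emph{degree} of $C$. For a non-constant map $g$ of compact Riemann surfaces put $\ram_g(t)=\deg g-\#g^{-1}(t)$. Then
\begin{equation}\label{eq:chain}
\ram_{g\circ h}(t)=\deg h\cdot\ram_g(t)+\sum_{P\in g^{-1}(t)}\ram_h(P).
\end{equation}

A critical point with infinite orbit forces an image of small degree to be rational.

\begin{lemma}\label{lem:rational}
There is $c_4>0$ with the following property. Let $N\ge2$ and $u\ge c_4\log N$. Suppose that $C$ and $C'=(f^{(u)},f^{(u)})(C)$ are curves of degree $\le N$, and let $e$ be the degree of the induced map $\pi\colon\widetilde C\to\widetilde C'$. Then $e>d^2N^2$, and $0<\ram_\pi(P)<e/2$ for some $P$. Moreover $\widetilde C'$ has genus $0$, and each of $x,y$ has just one pole on it.
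\end{lemma}

\begin{proof}
Write $x'$ for the first coordinate on $\widetilde C'$. From $x'\circ\pi=f^{(u)}\circ x$ we get $e\ge d^u/N$, which exceeds $d^2N^2$ if $c_4$ is large.

Let $\zeta$ be a critical point with $\hh_f(\zeta)>0$, and put $i=\lceil u/2\rceil$ and $t=f^{(i)}(\zeta)$. By the chain rule,
$$\ram_{f^{(u)}}(t)=\sum_{j=1}^ud^{u-j}\,\#\{\zeta':\ f'(\zeta')=0,\ f^{(j)}(\zeta')=t\},$$
where critical points are counted with multiplicity. The term $j=i$ is non-zero. Comparing canonical heights shows that only terms with $j\ge i-O(1)$ occur. Hence $\ram_{f^{(u)}}(t)\asymp d^{u/2}$.

The genus of $\widetilde C$ is at most $(N-1)^2$, so the total ramification of $x$ is at most $2N^2$. By \eqref{eq:chain},
$$e\ram_{x'}(t)+\sum_{x'(P)=t}\ram_\pi(P)=\deg x\cdot\ram_{f^{(u)}}(t)+O(N^2).$$
For large $c_4$ the right side lies strictly between $2N^2$ and $e/2$. So $\ram_{x'}(t)=0$, and the sum on the left lies in the same range. This gives the point $P$.

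Remove the poles of $x$ and $x'$ to obtain affine curves $C^\circ$ and $C'^\circ$. The Euler characteristic of $C^\circ$ is at least $-2N^2$, so the Riemann--Hurwitz formula gives
$$e\,\chi(C'^\circ)=\chi(C^\circ)+\sum_{P\in C'^\circ}\ram_\pi(P)>0.$$
Hence $C'^\circ$ is the affine line. The same argument applies to $y$.
\end{proof}

With three curves we can identify the middle one. The proof follows the method of \cite{Pak08}, with Faber polynomials in place of polynomials of least deviation.

\begin{proposition}\label{prop:curves}
Let $N\ge2$ and $u_0,u_1\ge c_4\log N$. Let $C_0,C_1,C_2$ be curves of degree $\le N$ with $C_{k+1}=(f^{(u_k)},f^{(u_k)})(C_k)$. Then $C_1$ is given by $y=H(x)$ or by $x=H(y)$, where $H$ is a polynomial with $H^{-1}(\KK)=\KK$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:rational}, $\widetilde C_1$ and $\widetilde C_2$ are rational, and on each of them $x$ and $y$ have one pole each. So $\pi\colon\widetilde C_1\to\widetilde C_2$, of degree $e$, is totally ramified at the pole of $x$ and at the pole of $y$. If these were different, $\pi$ would have no other ramification, which contradicts $0<\ram_\pi(P)<e/2$. So they coincide. In suitable coordinates, $C_1$ is parametrised by polynomials $(X(z),Y(z))$, the curve $C_2$ by polynomials $(X_2,Y_2)$, and $\pi$ is a polynomial with
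$$f^{(u_1)}\circ X=X_2\circ\pi,\qquad f^{(u_1)}\circ Y=Y_2\circ\pi.$$

Let $\phi(x)=x+O(1/x)$ be the B\"ottcher series, so that $\phi\circ f=\phi^d$. Let $\Phi_k$ be the polynomial part of $\phi^k$. Let $n\le N^2$ be the least common multiple of the degrees of $X$ and $Y$, and write $n=a\deg X=b\deg Y$. Then $\Theta=\phi(X)^a/\phi(Y)^b$ is a power series in $1/z$ with constant term $c\ne0$. Its $d^{u_1}$-th power is $\phi(X_2\circ\pi)^a/\phi(Y_2\circ\pi)^b$, a power series in $1/\pi(z)$. Hence $\Theta=c+O(z^{-e})$. Raise this to the power $d^j$, clear the denominator and compare polynomial parts. As $e>nd^2$, we obtain
\begin{equation}\label{eq:faber}
\Phi_a\circ f^{(j)}\circ X=c^{d^j}\,\Phi_b\circ f^{(j)}\circ Y\qquad(j=0,1,2).
\end{equation}

Put $S=\Phi_a$, $T=c\Phi_b$ and $\lambda=c^{1-d}$. The case $j=0$ says that $S\circ X=T\circ Y$; call this polynomial $Z$. Its degree is $n$. Every element of $\CC[X]\cap\CC[Y]$ has degree divisible by $n$, so by induction on the degree this ring is $\CC[Z]$. The case $j=1$ therefore gives a polynomial $g$ of degree $d$ with
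$$S\circ f=g\circ S,\qquad T\circ f=(\lambda g)\circ T.$$
The case $j=2$ now reads $g(g(Z))=\lambda^{-d}g(\lambda g(Z))$, that is, $g(\lambda t)=\lambda^dg(t)$.

If $g$ were a monomial, the zero set of $S$ would be totally invariant under $f$, and $f$ would be conjugate to $x^d$. So $g$ is not a monomial, and $\lambda$ is a root of unity. The iterates of $g$ and of $\lambda g$ differ by powers of $\lambda$, so these two polynomials have the same filled Julia set $\KK'$. Then $\KK=S^{-1}(\KK')=T^{-1}(\KK')$, and hence $X^{-1}(\KK)=Z^{-1}(\KK')=Y^{-1}(\KK)$. Theorem \ref{thm:dinh} completes the proof.
\end{proof}

If such a curve links two distant points of an orbit, the orbit is finite and short.

\begin{lemma}\label{lem:closing}
Let $H$ be a polynomial with $H^{-1}(\KK)=\KK$ and $\deg H<d^g$. If $f^{(g)}(x)=H(x)$ or $x=H(f^{(g)}(x))$, then the orbit of $x$ has $O(g)$ elements.
\end{lemma}

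\begin{proof}
The polynomials $H$ with $H^{-1}(\KK)=\KK$ form a semigroup containing $f$. Those of degree $1$ form a closed group $\Sigma$ of rotations about a point. It is finite, because $\KK$ is not a union of concentric circles. Let $H_0$ be an element of least degree $\ge2$. By repeated use of Theorem \ref{thm:dinh}, every element has the form $\tau\circ H_0^{(k)}$ with $\tau\in\Sigma$ and $k\ge0$. In particular $H_0\circ\Sigma\subset\Sigma\circ H_0$, so $H_0$ acts on $\CC/\Sigma$. There $f$ acts as $H_0^{(r)}$ for a fixed $r$, and $H$ as $H_0^{(k)}$ with $k<rg$. Either relation shows that the $H_0$-orbit of the class of $x$ has at most $2rg$ elements. So the $f$-orbit of $x$ has at most $2rg\,\#\Sigma$.
\end{proof}

\section{Proof of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:proof}

In this section we prove Theorem \ref{thm:time}. We first treat orbits along which the degree does not drop too far.

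\begin{proposition}\label{prop:main}
There are $c_5,D_0\ge2$ with the following property. Let $\alpha$ have degree $D\ge D_0$, and put $n_0=\lceil c_5\log D\rceil$. If $\alpha$ is $n_0$-bounded and $[K(\alpha_{n_0}):K]\ge\sqrt D$, then the orbit of $\alpha$ has at most $n_0$ elements.
\end{proposition}

\begin{proof}
We shall choose a large constant $\Lambda$, then $c_5$, then $D_0$. Let $i$ be least with $\mu(V_i)\le1/(\Lambda\log D)$, and put
$$\mu=\mu(V_i),\qquad L=\lceil1/\mu\rceil,\qquad m=m_1+iq,\qquad N=d^{4m}.$$
For large $D$ we have $L\asymp\Lambda\log D$ and $m\ll\log\log D$, so $N$ is at most a power of $\log D$. Take $c_5$ so large that $n_0\ge L+\lceil\log_dD\rceil$. Then each $\alpha_k$ with $k<L$ has degree between $\sqrt D$ and $D$, and is $\lceil\log_dD\rceil$-bounded. For large $D$ it is therefore $(4m+q)$-bounded as well.

Let $x\in\CC_v$ be a conjugate of $\alpha$ chosen uniformly at random, and put $x_k=f^{(k)}(x)$. Then $x_k$ is uniformly distributed over the conjugates of $\alpha_k$, and likewise for pairs. By Lemma \ref{lem:equi},
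\begin{equation}\label{eq:prob}
\Pr(x_k\in B)=\mu(B)+O(D^{-\gamma/2})
\end{equation}
for $k<L$ and all discs $B$ of any level.

Call a pair $(a,b)$ with $0\le a<b<L$ \emph{special} if $b-a>4m$ and some non-zero polynomial in $K[x,y]$ of degree $<N$ in each variable vanishes at $(\alpha_a,\alpha_b)$.

\smallskip
\emph{Step 1: there are more than $L$ special pairs.} Suppose that there are at most $L$. In this step the implied constants do not depend on $\Lambda$, provided that $D$ is large in terms of $\Lambda$.

Let $\mathcal N$ be the number of $k<L$ with $x_k\in A_i$. By \eqref{eq:prob}, $\EE\mathcal N=(1-\rho)L\mu+o(1)\gg1$. For $a\le b$, the probability that both $x_a$ and $x_b$ lie in $A_i$ is always $\ll\mu$. It is
\begin{itemize}
\item zero if $1\le b-a\le m-m_1$, by Lemma \ref{lem:visit}(a);
\item $\ll\mu^2$ if $m\le b-a\le4m$, by \eqref{eq:mixing} and \eqref{eq:prob};
\item $\ll\mu^2$ if $b-a>4m$ and $(a,b)$ is not special, by Lemma \ref{lem:pairs}.
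\end{itemize}
These cases cover all but $O(L)$ pairs. So $\EE\mathcal N^2\ll L\mu+L^2\mu^2\ll1$. By the Cauchy--Schwarz inequality there is $\sigma>0$, independent of $\Lambda$, with
\begin{equation}\label{eq:p1}
\Pr(\mathcal N>0)\ \ge\ 3\sigma.
\end{equation}

Put $n=\lfloor\varepsilon L\rfloor$ with $0<\varepsilon<1$. By \eqref{eq:prob}, $\Pr(x_k\in U_i)\ll\mu$. So we can fix $\varepsilon$, independent of $\Lambda$, such that
\begin{equation}\label{eq:p2}
\Pr(x_k\in U_i\text{ for some }k<n)\ \le\ \sigma.
\end{equation}

Next, for $1\le k\le n$ we have $\delta(B_k(x))=\prod_{t=1}^k\deg(f|B_t(x_{k-t}))$. This is at most $d^M$ unless $B_t(x_{k-t})$ is critical for some $t>M$. By Lemma \ref{lem:levels}(a) and \eqref{eq:prob}, that happens with probability at most $d\sum_{t>M}(1-1/d)^t+o(1)$. Fix $M$, independent of $\Lambda$, so that this is at most $\sigma/2$. By Markov's inequality, with probability at least $1-\sigma$ we have $\delta(B_k(x))\le d^M$ for at least half of the $k\le n$. So \eqref{eq:radius} gives
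\begin{equation}\label{eq:p3}
\Pr\bigl(r(B_n(x))>R\exp(-\theta n/(2d^M))\bigr)\ \le\ \sigma.
\end{equation}

By \eqref{eq:p1}--\eqref{eq:p3} and Proposition \ref{prop:local}, a proportion at least $\sigma$ of the conjugates of $\alpha$ are within $R\exp(-\theta n/(2d^M))$ of another conjugate. Lemma \ref{lem:disc}(b) gives $n\ll\log D$. But $n\gg\Lambda\log D$, a contradiction for large $\Lambda$. We fix such a $\Lambda$.

\smallskip
\emph{Step 2: three related curves.} For each special pair, take a polynomial as in the definition, and let $C_{ab}$ be a component over $\Kbar$ of its zero set passing through $(\alpha_a,\alpha_b)$. The conjugates of $C_{ab}$ are components too. Since $\alpha_a$ and $\alpha_b$ have degree $\ge\sqrt D>N$, it is neither vertical nor horizontal. So $C_{ab}$ is a curve of degree $\le N$, defined over an extension of $K$ of degree $\le N$.

Put $h=\lfloor\frac18\log_dD\rfloor$. Let $(a,b)$ and $(a',b')$ be special with $|a-a'|,|b-b'|\le h$, and put $a^*=\max\{a,a'\}$ and $b^*=\max\{b,b'\}$. We claim that
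\begin{equation}\label{eq:same}
(f^{(a^*-a)},f^{(b^*-b)})(C_{ab})=(f^{(a^*-a')},f^{(b^*-b')})(C_{a'b'}).
\end{equation}
Both curves contain $(\alpha_{a^*},\alpha_{b^*})$, have degree $\le Nd^h$, and are defined over a common extension of degree $\le N^2$. If they were different, B\'ezout's theorem would give $[K(\alpha_{a^*}):K]\le2N^4d^{2h}<\sqrt D$, contrary to the hypothesis.

The ratio $\deg x/\deg y$ lies in $[1/N,N]$ on $C_{ab}$, and applying $(f^{(u)},f^{(u')})$ multiplies it by $d^{u-u'}$. So \eqref{eq:same} implies $|(b-a)-(b'-a')|\le8m$.

Cover $[0,L)^2$ by $O(1)$ squares of side $h$. By Step 1, one of them contains $\gg L$ special pairs, and $\gg L/m$ of these have the same difference $g=b-a$. Since $L/m^2\to\infty$, we can choose three of them, $(a_k,a_k+g)$ for $k=0,1,2$, with $u_k=a_{k+1}-a_k\ge c_4\log N$. By \eqref{eq:same} their curves satisfy the hypothesis of Proposition \ref{prop:curves}.

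Hence $\alpha_{a_1+g}=H(\alpha_{a_1})$ or $\alpha_{a_1}=H(\alpha_{a_1+g})$, where $H^{-1}(\KK)=\KK$ and $\deg H\le N<d^g$. By Lemma \ref{lem:closing} the orbit of $\alpha$ has at most $a_1+O(g)=O(L)$ elements. This is at most $n_0$ if $c_5$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:time}]
For real $D\ge1$, let $T(D)$ be the supremum of the $n$ that occur in the theorem for points of degree at most $D$. The $0$-bounded points have bounded Weil height, so $T(D)$ is finite by Northcott's theorem.

Let $\alpha$ and $n$ be as in the theorem, with degree $D\ge D_0$ and $n\ge n_0$. The orbit of $\alpha$ has more than $n_0$ elements. By Proposition \ref{prop:main}, $\alpha_{n_0}$ has degree less than $\sqrt D$, and so $n-n_0\le T(\sqrt D)$. Therefore
$$T(D)\ \le\ \max\bigl\{T(D_0),\ \lceil c_5\log D\rceil+T(\sqrt D)\bigr\}\qquad(D\ge D_0).$$
Iterating this inequality and summing a geometric series gives $T(D)\ll\log2D$.
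\end{proof}

\section{Examples and consequences}\label{sec:examples}

In this section we give conditions that imply mixed reduction, and apply the theorems to the factorisation of iterates.

\begin{corollary}\label{cor:examples}
Let $f\in K[x]$ have degree $d$, and let $v$ be a place of residue characteristic $p>d$. Theorems \ref{thm:A} and \ref{thm:B} hold for $f$ in each of the following cases.
\begin{enumerate}[label=\rm(\alph*)]
\item $f$ has a repelling and a non-repelling cycle in $\CC_v$.
\item $f$ does not have potentially good reduction at $v$, and the multiplier of some cycle is an algebraic integer, for instance $0$ or a root of unity.
\item $f$ has $v$-integral coefficients, and its reduction $\bar f$ satisfies $2\le\deg\bar f<d$.
\end{enumerate}
\end{corollary}

\begin{proof}
Cases (a) and (b) follow from Definition \ref{def:mixed}. In case (c), $f(x)-x$ has an integral root, which is a non-repelling fixed point. Suppose that $f$ had potentially good reduction. Then the points with bounded orbit would form a closed disc $E$, mapped onto itself with degree $d$. It would contain the closed unit disc, and strictly so, because $f$ has degree $\deg\bar f<d$ there. But a disc about $0$ of radius $r>1$ is mapped onto one of radius at least $r^2$, a contradiction.
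\end{proof}

For example, let $f=x^d+ax^2$ with $d\ge3$, $p>d$ and $|a|_v>1$. The fixed point $0$ has multiplier $0$. There are also fixed points $x$ with $|x|_v>1$, and they are repelling, since their multiplier is $d+(2-d)ax$. So (a) applies. Case (c) covers every $f\in\ZZ[x]$ of degree $d\ge3$ for which some prime $p>d$ divides the leading coefficient but not the next one.

Finally, the theorems bound the degree of every point in a fibre of an iterate.

\begin{corollary}
Let $f$ be as in Theorem \ref{thm:A}. There is $\tau>1$ such that every point of exact period $n$ has degree $\gg\tau^n$ over $K$. If $\beta\in\Kbar$ is not periodic, every root of $f^{(n)}(x)-\beta$ has degree $\gg_\beta\tau^n$ over $K$.
\end{corollary}

\begin{proof}
The first statement follows from Theorem \ref{thm:B}. So does the second when $\beta$ is preperiodic, because a root then has more than $n$ points in its orbit. Otherwise a root has height $d^{-n}\hh_f(\beta)>0$, and Theorem \ref{thm:A} applies.
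\end{proof}

\end{document}
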